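\documentclass[twoside,a4paper,10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\mathrm d}
\newcommand{\Eh}{\widehat E}
\newcommand{\hh}{\widehat h}

\theoremstyle{plain}
\newtheorem*{teoA}{Theorem A}
\newtheorem*{teoB}{Theorem B}
\newtheorem*{coro}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defin*}{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\title[Extremal surfaces in stationary spacetimes]{On the Plateau problem and a Sacks--Uhlenbeck type theorem in stationary spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We carry over to two-dimensional domains the natural constraint with which Biliotti, Mercuri and Piccione studied closed geodesics. With it we solve the Plateau problem for spacelike surfaces of zero mean curvature vector in a class of stationary spacetimes of arbitrary dimension. We also find a closed surface of this kind in every four-dimensional spacetime with a complete timelike Killing field and a compact Cauchy surface. The solutions are conformal harmonic maps, immersed outside a closed set of dimension at most one.
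\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The variational construction of minimal surfaces is one of the founding chapters of geometric analysis. Douglas \cite{Dou} and Rad\'o \cite{Rad} proved that every rectifiable Jordan curve in Euclidean space spans a minimal disc. Morrey \cite{Mor48} did the same for contractible curves in homogeneously regular Riemannian manifolds. Closed minimal surfaces of arbitrary codimension came thirty years later. Sacks and Uhlenbeck \cite{SU1} found a minimal sphere in every compact manifold whose universal covering is not contractible, and incompressible minimal surfaces were obtained by Schoen and Yau \cite{SY} and by Sacks and Uhlenbeck \cite{SU2}.

For indefinite metrics, the existence theory is well developed when the normal bundle is negative definite, so that one looks for maxima of the area. This is the case of spacelike hypersurfaces in a spacetime, treated by Bartnik and Simon \cite{BS} and by Bartnik \cite{Bar}, and of surfaces in pseudo-hyperbolic spaces of signature $(2,n)$, treated by Labourie, Toulisse and Wolf \cite{LTW}. A parametric approach in Minkowski space goes back to Quien \cite{Qui}.

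In a spacetime of dimension at least four, a spacelike surface has both spacelike and timelike normal directions. The critical points of the area, called \emph{extremal surfaces} in the physics literature, then have infinite index and infinite coindex. Their existence is presupposed by the covariant entropy formula of Hubeny, Rangamani and Takayanagi \cite{HRT}. Wall \cite{Wall} proposed to obtain them by maximizing, over all Cauchy surfaces, the least area attained in each. That argument requires the null curvature condition and takes for granted some regularity of the resulting surface.

Harmonic maps from surfaces into Lorentzian manifolds have also been studied. Dirichlet problems for \emph{static} targets were solved by Greco \cite{Gre} and by Han, Jost, Liu and Zhao \cite{HJLZ}. For \emph{stationary} targets there are results on regularity \cite{Zhu} and on bubbling \cite{HZZ}. The solutions of a Dirichlet problem are in general not conformal, so they do not give extremal surfaces. To the best of our knowledge, the counterparts of the theorems of Morrey and of Sacks and Uhlenbeck have remained open in curved spacetimes of dimension at least four, except when the problem takes place inside a totally geodesic spacelike slice.

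We prove these counterparts for stationary spacetimes, with no assumption on the curvature. The Riemannian proofs rest on three properties of the Dirichlet energy. It controls the $H^1$ norm, which gives weak compactness. It is local, which allows cut and paste arguments and blow-up. It is conformally invariant, which turns harmonic maps into minimal surfaces. For a Lorentzian target the first property is lost, and the energy $E$ is unbounded from above and from below.

Our starting point is the idea of Biliotti, Mercuri and Piccione \cite{BMP}, who build on \cite{GP,Mas}. Given a timelike Killing field $\mathcal Y$, they restrict the geodesic action to the loops $\gamma$ for which $g(\dot\gamma,\mathcal Y)$ is constant. This keeps the critical points and makes the action nonnegative \cite[Section~5]{BMP}, so that Riemannian methods apply. For a map $X$ defined on a surface, the corresponding conservation law says that the $1$-form $g(\dd X,\mathcal Y)$ is co-closed. The set $\mathcal N$ of maps satisfying this law has the following properties:
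\begin{itemize}
\item it contains the harmonic maps;
\item every map into the space of orbits of $\mathcal Y$ lifts to $\mathcal N$, and the lift maximizes $E$;
\item on $\mathcal N$, the energy $E$ is comparable to a Riemannian energy.
\end{itemize}
For static targets this constraint also underlies \cite{Gre,HJLZ}.

The price of the constraint is the second property of the energy, since the lift to $\mathcal N$ is obtained by solving an elliptic equation and is not local. To recover locality we take the conserved current itself as an unknown. A co-closed $1$-form on a surface has a local potential $\varphi$. Written in terms of $\varphi$, the constrained energy becomes the Dirichlet energy of a \emph{Riemannian} metric plus the integral of a $2$-form, and this $2$-form has comass less than one because the slices are spacelike. The new functional has all three properties.

The change of unknown is classical as a correspondence between solutions. It is Calabi's duality between maximal and minimal graphs \cite{Cal}, extended to three-dimensional Killing submersions in \cite{LM,DLM}, and it is a version of Buscher's duality of sigma models \cite{Bus}. Functionals of the resulting type belong to the theory of surfaces of prescribed mean curvature \cite{HK,Gru,Riv,CZ,GZ}. What we add is the use of this duality as a coercive variational principle for the Lorentzian problem, in any codimension and with boundary conditions.

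To state the results we need two definitions. Manifolds are smooth and connected, and spacetimes have dimension at least three.

\begin{defin*}
An \emph{extremal surface} in a Lorentzian manifold $(M,g)$ is a smooth, harmonic, weakly conformal map $X$ from a connected Riemann surface into $M$, which is an immersion outside a closed set of Hausdorff dimension at most one.
\end{defin*}

Where it is an immersion, such a map is spacelike and has zero mean curvature vector (Lemma~\ref{lem:conf}). Singular curves are a familiar feature of conformal harmonic maps into Lorentzian manifolds \cite{ER,UY}.

\begin{defin*}
A \emph{regular splitting} of $(M,g)$ is an isometry with a product $S\times\R$ carrying the metric
\begin{equation}\label{eq:metric}
g=h-\beta\,(\dd t-\omega)^2.
\end{equation}
Here $h$ is a Riemannian metric, $\beta$ is a positive function and $\omega$ is a $1$-form on $S$, and we require:
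\begin{itemize}
\item[(R1)] $\kappa:=\sup_S\sqrt\beta\,|\omega|_h<1$;
\item[(R2)] there is $\Lambda\ge1$ such that, for each $p\in S$, there is an embedding $\psi_p$ of the closed unit ball of $\R^{\dim S}$ into $S$ with $\psi_p(0)=p$ and
\[
\Lambda^{-1}|v|\le|\dd\psi_p(v)|_h\le\Lambda|v|,\qquad \Lambda^{-1}\beta(p)\le\beta\circ\psi_p\le\Lambda\,\beta(p).
\]
\end{itemize}
\end{defin*}

Condition (R1) says that the slice $S\times\{0\}$ is uniformly spacelike, and (R2) is Morrey's homogeneous regularity. If $M$ has a complete timelike Killing field, then \emph{every} compact spacelike Cauchy surface is the slice of a regular splitting. So is every uniformly spacelike entire graph in Minkowski or anti-de Sitter space (Subsection~\ref{sub:split}). We write $\D$ for the open unit disc.

\begin{teoA}
Let $(M,g)$ have a regular splitting, and let $\Gamma$ be a smooth Jordan curve in its slice which is contractible in $M$. Then there is a continuous map $X:\overline\D\to M$ such that $X|_\D$ is an extremal surface of finite area and $X|_{\partial\D}$ is a weakly monotone parametrization of $\Gamma$.
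\end{teoA}

\begin{teoB}
Let $(M,g)$ be a spacetime with a complete timelike Killing field and a compact Cauchy surface.
\begin{itemize}
\item[(a)] If the universal covering of $M$ is not contractible, then there is an extremal surface $X:\Sp^2\to M$.
\item[(b)] Let $\Sigma$ be a closed oriented surface of positive genus, and let $f:\Sigma\to M$ be continuous and injective on fundamental groups. Then, for some conformal structure on $\Sigma$, there is an extremal surface $X:\Sigma\to M$ which induces the same homomorphism as $f$, up to conjugation.
\end{itemize}
\end{teoB}

\begin{coro}
Every four-dimensional spacetime with a complete timelike Killing field and a compact Cauchy surface contains a closed extremal surface.
\end{coro}

For closed surfaces the Killing field cannot be dispensed with (Remark~\ref{rem:GRW}). The limits of the results are discussed in Remark~\ref{rem:limits}.

Here is the plan of the paper. Section~\ref{sec:prel} fixes the notation. Section~\ref{sec:setup} introduces the constraint and the dual functional. In Section~\ref{sec:reg} we adapt Morrey's growth estimate to the local minimizers of this functional, and Theorem~A follows in Section~\ref{sec:plateau}. Section~\ref{sec:closed} deals with closed surfaces, by minimization in positive genus and by a minimax argument for spheres. The size of the singular set is estimated in Appendix~\ref{sec:sing}.

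\section{Preliminaries}\label{sec:prel}

\subsection{Regular splittings}\label{sub:split}
Let $\mathcal Y$ be a complete timelike Killing field and let $S$ be a smooth spacelike Cauchy surface. Such a surface exists whenever $M$ has a Cauchy surface \cite{BeS}, and all Cauchy surfaces are homeomorphic. Each orbit of $\mathcal Y$ crosses $S$ once and transversally, so the flow identifies $M$ with $S\times\R$ and $\mathcal Y$ with $\partial_t$. The metric takes the form \eqref{eq:metric}, with
\[
\beta=-g(\mathcal Y,\mathcal Y),\qquad \beta\omega=g(\mathcal Y,\cdot)|_{TS},\qquad h=g|_{TS}+\beta\omega^2.
\]
Since $h-\beta\omega^2$ is positive definite, $\sqrt\beta|\omega|_h<1$ at each point. If $S$ is compact, (R1) and (R2) follow.

Minkowski space has the regular splitting $S=\R^n$, $\beta=1$, $\omega=0$. For simply connected anti-de Sitter space, $S$ is hyperbolic space, $\beta=\cosh^2r$ and $\omega=0$, where $r$ is the distance from a point. Replacing the slice by the graph of a function $f$ leaves $h$ and $\beta$ unchanged and replaces $\omega$ by $\omega-\dd f$. We call the graph uniformly spacelike if (R1) still holds.

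From now on a regular splitting is fixed. By (R2), a curve issuing from $p$ of length less than $1/\Lambda$ stays in the image of $\psi_p$. Hence $h$ is complete, and for a fixed $p\in S$ there is $C$ with
\begin{equation}\label{eq:beta}
\beta(q)\le C\,e^{C\,\mathrm{dist}_h(p,q)},\qquad q\in S.
\end{equation}
We regard $(S,h)$ as a closed Riemannian submanifold of some $\R^m$ \cite{Mul}. Maps of class $H^1$ into $S$ are $H^1$ maps into $\R^m$ with values in $S$ almost everywhere.

\subsection{Conformal harmonic maps}
On a Riemann surface we use conformal coordinates $z=x+iy$, with $*\dd x=\dd y$ and $*\dd y=-\dd x$. Thus $a\wedge*b=\langle a,b\rangle\,\dd x\wedge\dd y$ for $1$-forms $a,b$, and $**=-1$. Area elements are omitted from conformally invariant integrals.

A smooth map $X$ into $M$ is \emph{harmonic} if it is critical, for compactly supported variations, for the energy
\[
E(X)=\tfrac12\int g(X_x,X_x)+g(X_y,X_y).
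\]
Equivalently, $\nabla_{\bar z}X_z=0$. In this case the quadratic differential $g(X_z,X_z)\,\dd z^2$ is holomorphic. It vanishes exactly when $X$ is \emph{weakly conformal}, that is, when $X^*g=\lambda|\dd z|^2$ for a function $\lambda$.

\begin{lem}\label{lem:conf}
Let $X$ be a smooth, harmonic, weakly conformal map of a connected Riemann surface into $M$. Then $\lambda\ge0$, and $\lambda>0$ exactly where $X$ is an immersion. There $X$ is spacelike with zero mean curvature vector, and $E(X)$ is the area of $X$. If $X$ is an immersion at one point, then it is an extremal surface.
\end{lem}

\begin{proof}
A Lorentzian vector space contains no plane on which the metric is negative definite or zero. This gives the assertions on $\lambda$, and $E(X)=\int\lambda$. A conformal immersion is harmonic if and only if its mean curvature vector vanishes. The last assertion follows from Proposition~\ref{prop:sing}.
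\end{proof}

\section{The variational setup}\label{sec:setup}

\subsection{The natural constraint}
Write $X=(u,t)$, with $u$ taking values in $S$, and abbreviate $\beta\circ u$ to $\beta$. Set
\[
\eta_X=\dd t-u^*\omega,\qquad \xi_X=\beta*\eta_X .
\]
Then $g(\dd X,\mathcal Y)=-\beta\eta_X$ and
\[
E(X)=\tfrac12\int|\dd u|^2-\beta|\eta_X|^2 .
\]
For an arbitrary $1$-form $\xi$ on the domain we define the \emph{dual energy}
\begin{equation}\label{eq:dual}
\Eh(u,\xi)=\mathcal D(u,\xi)+\int u^*\omega\wedge\xi,\qquad
\mathcal D(u,\xi)=\tfrac12\int|\dd u|^2+\beta^{-1}|\xi|^2 .
\end{equation}

\begin{lem}\label{lem:identity}
The following relations hold pointwise between the integrands, and hence between the integrals:
\begin{gather}
(1-\kappa)\,\mathcal D(u,\xi)\le\Eh(u,\xi)\le(1+\kappa)\,\mathcal D(u,\xi),\label{eq:coercive}\\
\Eh(u,\xi)=E(X)+\tfrac12\int\beta^{-1}|\xi-\xi_X|^2+\int\dd t\wedge\xi .\label{eq:identity}
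\end{gather}
\end{lem}

\begin{proof}
By (R1),
\[
|u^*\omega\wedge\xi|\le\kappa\,|\dd u|\,\beta^{-1/2}|\xi|\le\tfrac\kappa2\big(|\dd u|^2+\beta^{-1}|\xi|^2\big),
\]
which is \eqref{eq:coercive}. Since $\langle\xi,*\eta_X\rangle\,\dd x\wedge\dd y=-\xi\wedge\eta_X$, we have
\[
\tfrac12\beta^{-1}|\xi-\xi_X|^2\,\dd x\wedge\dd y
=\tfrac12\big(\beta^{-1}|\xi|^2+\beta|\eta_X|^2\big)\,\dd x\wedge\dd y+\xi\wedge\eta_X .
\]
Substituting $\xi\wedge\eta_X=u^*\omega\wedge\xi-\dd t\wedge\xi$ gives \eqref{eq:identity}.
\end{proof}

Let $\Sigma$ be a closed Riemann surface or the closed disc. Consider the maps $X=(u,t)$ with $u$ continuous and of class $H^1$, with $t\in H^1$, and with $t=0$ on $\partial\Sigma$. Among them, set
\[
\mathcal N=\big\{X:\ \dd\xi_X=0\text{ in the sense of distributions}\big\}.
\]
This is the two-dimensional version of the constraint of \cite{BMP}.

\begin{prop}\label{prop:constraint}
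For each $u$ there is $t$ with $X=(u,t)\in\mathcal N$, unique up to a constant if $\Sigma$ is closed and unique otherwise. For this $X$,
\begin{equation}\label{eq:minmax}
E(X)=\max_{t'}E(u,t')=\min_{\dd\xi=0}\Eh(u,\xi)=\Eh(u,\xi_X),
\end{equation}
where $\xi$ ranges over the closed forms of class $L^2$. In particular,
\[
E(X)\ge\tfrac{1-\kappa}2\int|\dd u|^2+\beta|\eta_X|^2\qquad\text{on }\mathcal N.
\]
\end{prop}

\begin{proof}
The function $\beta\circ u$ lies between two positive constants. Thus $-E(u,\cdot)$ is a coercive and strictly convex quadratic functional, modulo constants if $\Sigma$ is closed. Its Euler--Lagrange equation is $\dd\xi_X=0$. This gives existence, uniqueness and the first equality. If $\xi$ is closed, the last term in \eqref{eq:identity} vanishes. So $\Eh(u,\xi)\ge E(X)$, with equality for $\xi=\xi_X$. The final inequality follows from \eqref{eq:coercive}.
\end{proof}

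\subsection{The dual problem}
By \eqref{eq:minmax}, minimizing $E$ on $\mathcal N$ amounts to minimizing $\Eh$ jointly in $u$ and in the closed form $\xi$. Locally $\xi=\dd\varphi$. On $S\times\R$, with second coordinate $\varphi$, consider the Riemannian metric and the $2$-form
\[
\hh=h+\beta^{-1}\dd\varphi^2,\qquad\Theta=\omega\wedge\dd\varphi .
\]
For $w=(u,\varphi)$ we write $\mathcal D(w)$ and $\Eh(w)$ in place of $\mathcal D(u,\dd\varphi)$ and $\Eh(u,\dd\varphi)$. Then
\[
\mathcal D(w)=\tfrac12\int|\dd w|^2,\qquad\Eh(w)=\mathcal D(w)+\int w^*\Theta,
\]
where $|\dd w|$ is computed with $\hh$. The Euler--Lagrange equation of $\Eh$ says that the tension field of $w$ is dual to $\dd\Theta(\cdot,w_x,w_y)$. In local coordinates of the target, or after an isometric embedding, it is a conformally invariant system
\begin{equation}\label{eq:EL}
\Delta w=G(w)(\nabla w,\nabla w),
\end{equation}
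with $G$ smooth in $w$ and quadratic in $\nabla w$. Continuous $H^1$ weak solutions of such systems are smooth \cite[Ch.~8]{LU}.

The derivative of $\Eh$ with respect to $\xi$, in the direction of a $1$-form $\zeta$, is
\begin{equation}\label{eq:theta}
-\int\zeta\wedge\vartheta,\qquad\text{where}\quad\vartheta=u^*\omega-\beta^{-1}*\xi .
\end{equation}

\begin{prop}\label{prop:duality}
Let $u$ and $\xi$ be smooth, with $\xi$ closed. Assume that $w=(u,\varphi)$ solves \eqref{eq:EL} for each local primitive $\varphi$ of $\xi$. Then $\vartheta$ is closed. If $\vartheta=\dd t$, then $X=(u,t)$ is harmonic and $\xi_X=\xi$. Moreover, $X$ is weakly conformal if and only if $w$ is.
\end{prop}

\begin{proof}
Taking $\zeta$ in \eqref{eq:theta} to be the differential of a function with small support, we get $\dd\vartheta=0$. If $\dd t=\vartheta$, then $\eta_X=-\beta^{-1}*\xi$, so $\xi_X=\xi$. In particular $\xi_X$ is closed, and $X$ is critical for variations of $t$.

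Now vary $u$ in a small disc, keeping $t$ and $\xi$ fixed. In \eqref{eq:identity} the last term does not change, and the middle term vanishes to second order. Hence $E$ and $\Eh$ have the same first variation, and $X$ is harmonic. Finally,
\[
w^*\hh-X^*g=\beta\big(*\eta_X\otimes*\eta_X+\eta_X\otimes\eta_X\big)=\beta|\eta_X|^2\,|\dd z|^2,
\]
which proves the last assertion.
\end{proof}

\section{Regularity of local minimizers}\label{sec:reg}

A map $w=(u,\varphi)$ on a planar domain has \emph{finite energy} if $u\in H^1$, $\varphi\in W^{1,1}$ and $\mathcal D(w)<\infty$. It is a \emph{local minimizer} if, on each relatively compact disc, it minimizes $\Eh$ among the finite energy maps with the same trace. The argument of this section is that of Morrey \cite{Mor48}. It applies because $\Eh$ is local and satisfies \eqref{eq:coercive}.

\begin{lem}\label{lem:fill}
There are $\varepsilon_0,C_0>0$ with the following property. Let $w:\partial\D\to S\times\R$ be absolutely continuous, with $\varepsilon:=\int_0^{2\pi}|w_\theta|^2\,\dd\theta\le\varepsilon_0$. Then $w$ has a continuous extension $\widetilde w$ to $\overline\D$ of finite energy, with $\mathcal D(\widetilde w)\le C_0\varepsilon$.
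\end{lem}

\begin{proof}
If $2\pi\varepsilon_0<\Lambda^{-2}$, the loop $u$ lies in the image of $\psi_p$, where $p=u(1)$. In the coordinates $\big(\psi_p^{-1},\varphi/\sqrt{\beta(p)}\big)$, the metric $\hh$ is equivalent to the Euclidean one, with constants depending only on $\Lambda$. The range of these coordinates is convex, so we may take the Euclidean harmonic extension. Its Dirichlet integral is at most the integral of the squared tangential derivative of its boundary values.
\end{proof}

Let $\Omega$ be a domain such that $r^{-1}\Omega$ is bi-Lipschitz equivalent to $\D$. Then the lemma holds on $\Omega$, with $\varepsilon=r\int_{\partial\Omega}|\partial_sw|^2\,\dd s$, and with constants that depend also on the bi-Lipschitz constant.

\begin{prop}\label{prop:interior}
Let $w$ be a local minimizer with $\mathcal D(w)\le K$. Let $B_R(z)$ be a disc in its domain, and set $\Phi(r)=\int_{B_r(z)}|\dd w|^2$. Then
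\begin{equation}\label{eq:growth}
\Phi(r)\le(r/R)^{2\mu}\,\Phi(R),\qquad0<r\le R,
\end{equation}
where $\mu>0$ depends only on $\kappa$, $\Lambda$ and $K$. Moreover, $w$ is a smooth solution of \eqref{eq:EL}.
\end{prop}

\begin{proof}
For almost every $r$, the trace of $w$ on $\partial B_r(z)$ is absolutely continuous and $\int|w_\theta|^2\,\dd\theta\le r\Phi'(r)$. If $r\Phi'(r)\le\varepsilon_0$, we compare $w$ with the extension given by Lemma~\ref{lem:fill}. By \eqref{eq:coercive},
\[
(1-\kappa)\,\Phi(r)\le2(1+\kappa)\,C_0\,r\Phi'(r).
\]
If $r\Phi'(r)>\varepsilon_0$, then $\Phi(r)\le2K\le2K\varepsilon_0^{-1}r\Phi'(r)$. In both cases $2\mu\,\Phi(r)\le r\Phi'(r)$ for a suitable $\mu$, and \eqref{eq:growth} follows by integration.

By the Dirichlet growth theorem \cite[Theorem~3.5.2]{Mor66}, $u$ is locally H\"older continuous. Then $\beta\circ u$ is locally bounded, and the same theorem applies to $\varphi$. Thus $w$ is a continuous $H^1$ weak solution of \eqref{eq:EL}, and it is smooth.
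\end{proof}

\section{The Plateau problem}\label{sec:plateau}

\subsection{Existence of a minimizer}
We regard $\Gamma$ as an oriented curve in $S$. A \emph{weakly monotone parametrization} of $\Gamma$ is a continuous map $\partial\D\to\Gamma$ of degree one whose lift to the universal coverings is nondecreasing.

Let $\mathcal C$ be the set of finite energy maps $w=(u,\varphi)$ on $\D$ for which the trace of $u$ is such a parametrization. \emph{No boundary condition is imposed on $\varphi$.} Since $\Gamma$ is contractible, $\mathcal C$ is not empty.

\begin{prop}\label{prop:existence}
The functional $\Eh$ attains its infimum on $\mathcal C$.
\end{prop}

\begin{proof}
Let $w_j=(u_j,\varphi_j)$ be a minimizing sequence. By \eqref{eq:coercive}, $\mathcal D(w_j)$ is bounded. Both $\mathcal C$ and $\Eh$ are invariant under the conformal automorphisms of $\D$ and under the addition of constants to $\varphi$. So we may assume that $\int\varphi_j=0$, and that the $u_j$ send three fixed points of $\partial\D$ to three fixed points of $\Gamma$.

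By the Courant--Lebesgue lemma, the traces of the $u_j$ are equicontinuous \cite[Ch.~I]{Str}. Passing to a subsequence, $u_j\to u$ weakly in $H^1$, almost everywhere, and uniformly on $\partial\D$. The limit takes values in $S$, and its trace is a weakly monotone parametrization of $\Gamma$.

The functions $\mathrm{dist}_h(p,u_j)$ have bounded traces, and their gradients are bounded by $|\dd u_j|$. So they are bounded in $H^1$. By Trudinger's inequality and \eqref{eq:beta}, the functions $\beta\circ u_j$ are bounded in $L^3$. Hence
\[
\|\dd\varphi_j\|_{L^{3/2}}\le\big\|\beta^{1/2}\big\|_{L^6}\,\big\|\beta^{-1/2}\dd\varphi_j\big\|_{L^2}
\]
is bounded, and we may assume that $\varphi_j\to\varphi$ weakly in $W^{1,3/2}$.

Extend $\omega_q$ to $\R^m$ by zero on the normal space of $S$ at $q$. The integrand of $\Eh$ is then a positive definite quadratic form in $(\dd u,\dd\varphi)$, with coefficients that depend continuously on $u$. By Egorov's theorem, there are sets $A\subset\D$ with complement of arbitrarily small measure on which $u$ is bounded and $u_j\to u$ uniformly. On such a set the coefficients converge uniformly. Moreover $(\dd u_j,\dd\varphi_j)$ is bounded in $L^2(A)$ for large $j$, so it converges weakly there. By convexity and positivity, the integral defining $\Eh(u,\varphi)$, restricted to $A$, is at most $\liminf\Eh(w_j)$. Exhausting $\D$ by such sets and using \eqref{eq:coercive}, we see that $(u,\varphi)$ belongs to $\mathcal C$ and is a minimizer.
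\end{proof}

\subsection{Continuity up to the boundary}

\begin{prop}\label{prop:boundary}
Let $w$ minimize $\Eh$ on $\mathcal C$. Then $w$ is smooth in $\D$, and there are $K,\mu>0$ such that
\begin{equation}\label{eq:global}
\int_{\D\cap B_r(z)}|\dd w|^2\le Kr^{2\mu}\qquad\text{for all }z\in\overline\D,\ r>0.
\end{equation}
In particular, $w$ is H\"older continuous on $\overline\D$.
\end{prop}

\begin{proof}
The map $w$ is a local minimizer, so Proposition~\ref{prop:interior} applies. Choose $r_0\le\frac12$ so small that, for every $z\in\partial\D$, the arc $u\big(\partial\D\cap B_{r_0}(z)\big)$ has at most half the length of $\Gamma$. Fix $z\in\partial\D$, and for $r\le r_0$ set
\[
\Omega_r=\D\cap B_r(z),\qquad \Phi(r)=\int_{\Omega_r}|\dd w|^2 .
\]
The boundary of $\Omega_r$ consists of an arc $c_r\subset\partial B_r(z)$ and an arc $i_r\subset\partial\D$, with common endpoints $a$ and $b$. Both arcs have length comparable to $r$. The domains $r^{-1}\Omega_r$ are uniformly bi-Lipschitz equivalent to $\D$.

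For almost every $r$, the restriction of $w$ to $c_r$ is absolutely continuous up to the endpoints, where $u$ agrees with its trace. Also $r\int_{c_r}|\partial_sw|^2\,\dd s\le r\Phi'(r)$. Suppose that $r\Phi'(r)$ is smaller than a suitable constant. Then $u(c_r)$ lies in a fixed compact neighborhood of $\Gamma$, on which $\beta$ is bounded above and below, and
\[
\mathrm{dist}_h\big(u(a),u(b)\big)^2+|\varphi(a)-\varphi(b)|^2\le C\,r\Phi'(r).
\]
As $\Gamma$ is smooth and embedded, the length of the arc $u(i_r)$ is at most a constant times $\mathrm{dist}_h\big(u(a),u(b)\big)$.

Define new boundary values $\widetilde w$ on $\partial\Omega_r$ as follows. On $c_r$ they coincide with $w$. On $i_r$, the first component runs through the arc $u(i_r)$ with constant speed, and the second interpolates linearly between $\varphi(a)$ and $\varphi(b)$. Then
\[
r\int_{\partial\Omega_r}|\partial_s\widetilde w|^2\,\dd s\le C\,r\Phi'(r).
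\]
Extend $\widetilde w$ to $\Omega_r$ by Lemma~\ref{lem:fill}, and by $w$ to the rest of $\D$. The result belongs to $\mathcal C$. As in the proof of Proposition~\ref{prop:interior}, minimality gives $2\mu\,\Phi(r)\le r\Phi'(r)$ for almost every $r\le r_0$, with $\mu>0$ independent of $z$. This proves \eqref{eq:global} for $z\in\partial\D$.

Now let $z\in\D$, let $d=1-|z|$, and let $z'$ be a nearest boundary point. For $r\ge d$ we use the inclusion $B_r(z)\subset B_{2r}(z')$. For $r<d$ we apply \eqref{eq:growth} with $R=d$, and then the case $r=d$. This gives \eqref{eq:global} in general, with the smaller of the two exponents. H\"older continuity of $u$, and then of $\varphi$, follows from the Dirichlet growth theorem.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $w=(u,\varphi)$ minimize $\Eh$ on $\mathcal C$. The orientation preserving diffeomorphisms of $\overline\D$ preserve $\mathcal C$ and the integral $\int w^*\Theta$. Hence $\mathcal D(w)$ is stationary under all of them. By the classical inner variation argument \cite[Ch.~I]{Str}, the Hopf differential of $w$ is holomorphic and real along $\partial\D$, so it vanishes. Thus $w$ is weakly conformal.

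By Proposition~\ref{prop:duality}, the form $\vartheta=u^*\omega-\beta^{-1}*\dd\varphi$ is closed. So $\vartheta=\dd t$ on $\D$, and $X=(u,t)$ is harmonic and weakly conformal. Since $u(\overline\D)$ is compact, $|\dd t|\le C|\dd w|$. By \eqref{eq:global}, $t$ is of class $H^1$ and H\"older continuous on $\overline\D$.

The boundary values of $\varphi$ are free. So we may take $\zeta=\dd\chi$ in \eqref{eq:theta}, for any $\chi\in C^\infty(\overline\D)$, and we obtain
\[
0=-\int_\D\dd\chi\wedge\dd t=\int_{\partial\D}t\,\dd\chi .
\]
Therefore $t$ is constant on $\partial\D$, and we normalize this constant to be zero. Then $X|_{\partial\D}$ is a weakly monotone parametrization of $\Gamma$. Moreover $X\in\mathcal N$, so $E(X)=\Eh(w)$ is finite.

By Lemma~\ref{lem:conf}, it remains to show that $X$ is an immersion somewhere. Otherwise $\dd u$ has rank at most one everywhere. Choose a $1$-form $\nu$ on $S$ which is closed on a tubular neighborhood of $\Gamma$ and satisfies $\int_\Gamma\nu=1$. For $r$ close to $1$, the loop $u|_{\partial B_r(0)}$ is homotopic to $\Gamma$ within that neighborhood. Hence
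\[
1=\int_{\partial B_r(0)}u^*\nu=\int_{B_r(0)}u^*\dd\nu=0,
\]
a contradiction.
\end{proof}

\section{Closed extremal surfaces}\label{sec:closed}

In this section $S$ is compact.

\subsection{Surfaces of positive genus}
We use the following facts from \cite{SY}; see also \cite{SU2}. Let $\Sigma$ be a closed oriented surface of positive genus.
\begin{itemize}
\item[(S1)] Every $u\in H^1(\Sigma,S)$ induces a homomorphism $\pi_1(\Sigma)\to\pi_1(S)$, defined up to conjugation, which is the usual one if $u$ is continuous. It does not change if $u$ is modified inside a disc. If $u_j\to u$ weakly in $H^1$, then infinitely many $u_j$ induce the same homomorphism as $u$.
\item[(S2)] Suppose that the maps $u_j$ induce injective homomorphisms and have bounded Dirichlet energies with respect to conformal structures $c_j$. Then, after passing to a subsequence and pulling back by orientation preserving diffeomorphisms, the $c_j$ converge smoothly.
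\end{itemize}

\begin{prop}\label{prop:genus}
Let $\rho:\pi_1(\Sigma)\to\pi_1(S)$ be an injective homomorphism induced by a continuous map. Then, for some conformal structure on $\Sigma$, there is an extremal surface $X=(u,t):\Sigma\to M$ such that $u$ induces $\rho$.
\end{prop}

\begin{proof}
Consider the triples $(c,u,\xi)$, where $c$ is a conformal structure, $\xi$ is a closed $1$-form of class $L^2$, and $u\in H^1(\Sigma,S)$ induces $\rho$ up to an orientation preserving diffeomorphism of $\Sigma$. Let $(c_j,u_j,\xi_j)$ be a minimizing sequence for $\Eh$. By \eqref{eq:coercive} and (S2), we may assume that $c_j\to c$ smoothly, that $u_j\to u$ weakly in $H^1$ and almost everywhere, and that $\xi_j\to\xi$ weakly in $L^2$. By (S1) the limit is admissible. By the semicontinuity argument of Proposition~\ref{prop:existence} it is a minimizer. Pulling it back by a diffeomorphism, we may assume that $u$ induces $\rho$.

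In a coordinate disc write $\xi=\dd\varphi$. Replacing $(u,\varphi)$, on a smaller disc, by a map with the same trace gives an admissible triple. So $w=(u,\varphi)$ is a local minimizer, and it is a smooth solution of \eqref{eq:EL} by Proposition~\ref{prop:interior}. The term $\int u^*\omega\wedge\xi$ does not depend on $c$. Hence $\mathcal D(u,\xi)$ is stationary under all variations of $c$, which means that $w$ is weakly conformal.

We may add to $\xi$ any smooth closed form $\zeta$, exact or not. By \eqref{eq:theta}, $\int\zeta\wedge\vartheta=0$ for all of them. By Poincar\'e duality the closed form $\vartheta$ is exact, say $\vartheta=\dd t$. By Proposition~\ref{prop:duality}, $X=(u,t)$ is harmonic and weakly conformal. Finally $E(X)=\Eh(u,\xi)>0$, by \eqref{eq:minmax} and \eqref{eq:coercive}, because $u$ is not constant. Lemma~\ref{lem:conf} concludes the proof.
\end{proof}

\subsection{A perturbed functional and the Palais--Smale condition}
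The metric $\hh$ and the form $\Theta$ descend to the compact manifold $N=S\times(\R/\Z)$. Embed $N$ isometrically in a Euclidean space $\R^\ell$, and let $P(y)$ be the orthogonal projection onto $T_yN$. Give $\Sp^2$ the round metric of area $1$. For $x\in\Sp^2$, $y\in N$ and a linear map $p:T_x\Sp^2\to\R^\ell$, set
\[
Q(x,y,p)=|p|^2+2\,\Theta_y\big(P(y)pe_1,P(y)pe_2\big),
\]
where $(e_1,e_2)$ is a positive orthonormal basis. As in Lemma~\ref{lem:identity},
\[
(1-\kappa)|p|^2\le Q(x,y,p)\le(1+\kappa)|p|^2 .
\]
Write $e(w)=Q(x,w,\dd w)$, so that $\Eh(w)=\frac12\int e(w)$. For $1<\alpha\le2$, define
\[
E_\alpha(w)=\int_{\Sp^2}F(x,w,\dd w),\qquad F=(1+Q)^\alpha .
\]
This is a $C^1$ functional on $\mathcal M_\alpha=W^{1,2\alpha}(\Sp^2,N)$, which is a complete Finsler manifold consisting of continuous maps.

We follow the scheme of \cite{SU1}, but we raise the \emph{whole} integrand to the power $\alpha$. If only the Dirichlet term were perturbed, a blow-up limit could solve the equation with $\dd\Theta$ multiplied by an unknown factor; compare \cite{CZ,GZ}. Such a limit would not correspond to a surface in $(M,g)$.

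\begin{lem}\label{lem:PS}
$E_\alpha$ satisfies the Palais--Smale condition on $\mathcal M_\alpha$.
\end{lem}

\begin{proof}
A Palais--Smale sequence $(w_j)$ is bounded in $W^{1,2\alpha}$. So we may assume that it converges to some $w$ weakly and uniformly. The tangent vectors $\zeta_j=P(w_j)(w_j-w)$ are bounded in $W^{1,2\alpha}$ and tend to zero uniformly. Since $P(w_j)\dd w_j=\dd w_j$ and $P(w)\dd w=\dd w$, we have $\dd\zeta_j-(\dd w_j-\dd w)\to0$ in $L^{2\alpha}$. Hence $\dd E_\alpha(w_j)\zeta_j\to0$ gives
\[
\int F_p(x,w_j,\dd w_j)\cdot(\dd w_j-\dd w)\to0 .
\]
By weak convergence, the same holds with $F_p(x,w_j,\dd w)$ in place of $F_p(x,w_j,\dd w_j)$. Now $F_{pp}\ge c\,|p|^{2\alpha-2}\,\mathrm{Id}$ with $c>0$, and therefore
\[
\big(F_p(x,y,p)-F_p(x,y,q)\big)\cdot(p-q)\ge c'\,|p-q|^{2\alpha}
\]
with $c'>0$. It follows that $\dd w_j\to\dd w$ in $L^{2\alpha}$.
\end{proof}

\begin{lem}\label{lem:minimax}
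Assume that $\pi_k(S)\ne0$ for some $k\ge2$. Then there are $\delta,K>0$ such that, for every $\alpha\in(1,2]$, the functional $E_\alpha$ has a critical point $w_\alpha$ with $1+\delta\le E_\alpha(w_\alpha)\le K$.
\end{lem}

\begin{proof}
Let $I$ be the closed unit ball of $\R^{k-2}$. Consider the continuous maps $\sigma:I\to\mathcal M_\alpha$ that send $\partial I$ to constant maps. Each of them defines a continuous map $\widehat\sigma:\Sp^k\to N$ by
\[
\widehat\sigma\big(a,\sqrt{1-|a|^2}\,x\big)=\sigma(a)(x),\qquad a\in I,\ x\in\Sp^2,
\]
where in this formula $\Sp^2$ is the unit sphere of $\R^3$. Let $\mathcal A$ be the set of those $\sigma$ for which $\widehat\sigma$ is not null-homotopic, and set
\[
c_\alpha=\inf_{\sigma\in\mathcal A}\,\max_{a\in I}E_\alpha\big(\sigma(a)\big).
\]
A smooth essential map $\Sp^k\to N$ gives an element of $\mathcal A$. So $c_\alpha\le K$, with $K$ independent of $\alpha$.

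For the lower bound we use an averaging argument in the spirit of Brezis and Nirenberg \cite{BN}. For $y$ in the open unit ball of $\R^3$, let $m_y$ be a M\"obius transformation of the ball with $m_y(0)=y$. For $w\in\mathcal M_\alpha$, let $\overline w(y)\in\R^\ell$ be the mean of $w\circ m_y$ over $\Sp^2$. This is the hyperbolic Poisson integral of $w$. It extends continuously to the closed ball with boundary values $w$, and it depends continuously on $w$ in the uniform norm. It is constant if $w$ is. By the Poincar\'e inequality and conformal invariance,
\[
\mathrm{dist}\big(\overline w(y),N\big)^2\le\int|w\circ m_y-\overline w(y)|^2\le C\int|\dd w|^2 .
\]
Hence there is $\varepsilon_1>0$ such that $\overline w$ takes values in a tubular neighborhood of $N$ whenever $\int|\dd w|^2<\varepsilon_1$. If all the maps $\sigma(a)$ satisfied this bound, projecting their extensions onto $N$ would extend $\widehat\sigma$ to the ball of $\R^{k+1}$. So $c_\alpha\ge1+(1-\kappa)\varepsilon_1$.

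Constant maps have $E_\alpha=1$. Thus $\mathcal A$ is preserved by the deformations of $\mathcal M_\alpha$ supported near the level $c_\alpha$. By Lemma~\ref{lem:PS} and the minimax principle \cite{Pal}, $c_\alpha$ is a critical value.
\end{proof}

\begin{lem}\label{lem:alphareg}
There are $\alpha_0>1$ and $C>0$ such that, for $1<\alpha<\alpha_0$, every critical point $w$ of $E_\alpha$ is of class $W^{2,4}$. In every stereographic coordinate it satisfies, for $|z|\le2$,
\begin{equation}\label{eq:almost}
\big|\Delta w-G(w)(\nabla w,\nabla w)\big|\le C(\alpha-1)\big(|\nabla^2w|+|\nabla w|^2+|\nabla w|\big).
\end{equation}
\end{lem}

\begin{proof}
Set $V=(1+|p|^2)^{1/2}$. In local coordinates, $F_{pp}$ is bounded above and below by positive multiples of $V^{2\alpha-2}$. The derivatives $F_p$, $F_{px}$, $F_{py}$ are $O(V^{2\alpha-1})$, and the derivatives of $F$ in $x$ and $y$ are $O(V^{2\alpha})$. Since $w$ is H\"older continuous, Morrey's difference quotient theorem \cite[\S1.11]{Mor66} gives $w\in W^{2,2}$, as in \cite[Proposition~2.3]{SU1}. In particular $\nabla w\in L^q$ for all $q<\infty$.

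Let $e_0(w,\nabla w)$ be the density of $e(w)$ with respect to $\dd x\,\dd y$. The first variation of $E_\alpha$ is that of $\int e_0$, with the weight $\alpha(1+e)^{\alpha-1}$ inserted under the integral sign. Integrating by parts and dividing by the weight, we get
\[
\Delta w-G(w)(\nabla w,\nabla w)=-\frac{\alpha-1}{2(1+e)}\,P(w)\sum_{i=1}^2\partial_ie\;\frac{\partial e_0}{\partial p_i}.
\]
We have
\[
|\nabla e|\le C|\nabla w|\big(|\nabla^2w|+|\nabla w|^2+|\nabla w|\big),\quad
\Big|\frac{\partial e_0}{\partial p}\Big|\le C|\nabla w|,\quad
|\nabla w|^2\le C(1+e),
\]
and \eqref{eq:almost} follows.

The right-hand side of the equation has the form $b\cdot\nabla^2w+f$, with $f\in L^4$ and $|b|\le C(\alpha-1)$. For $\alpha$ close to $1$, the operator $\Delta-b\cdot\nabla^2$ on a disc is an isomorphism from $W^{2,q}\cap W^{1,q}_0$ onto $L^q$, for $q=2$ and for $q=4$. Applying this to the product of $w$ with a cutoff function, we obtain $w\in W^{2,4}$.
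\end{proof}

\subsection{Extremal spheres}

\begin{prop}\label{prop:sphere}
If $\pi_k(S)\ne0$ for some $k\ge2$, then \eqref{eq:EL} has a nonconstant smooth solution $w:\Sp^2\to N$.
\end{prop}

\begin{proof}
We begin with a compactness statement. Let $v_j$ be $W^{2,4}$ maps of the disc $|z|\le2$ into $N$, with uniformly bounded gradients, which satisfy \eqref{eq:almost} with $\alpha_j\to1$. For a cutoff function $\chi$, the Calder\'on--Zygmund inequality gives
\[
\|\nabla^2(\chi v_j)\|_{L^4}\le C(\alpha_j-1)\,\|\nabla^2(\chi v_j)\|_{L^4}+C .
\]
So the $v_j$ are bounded in $W^{2,4}$ on the disc $|z|\le1$. A subsequence converges there in $C^1$, and the limit solves \eqref{eq:EL}.

Now take $\alpha_j\to1$, let $w_j=w_{\alpha_j}$ be given by Lemma~\ref{lem:minimax}, and set $L_j=\max|\dd w_j|$.

Suppose first that $L_j$ has a bounded subsequence. Then a further subsequence of $w_j$ converges in $C^1(\Sp^2)$ to a solution $w$ of \eqref{eq:EL}. Since $1+\int e(w)=\lim E_{\alpha_j}(w_j)\ge1+\delta$, the map $w$ is not constant.

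Suppose now that $L_j\to\infty$. Choose stereographic coordinates centered at maximum points of $|\dd w_j|$, and set $v_j(z)=w_j(z/L_j)$. These maps have uniformly bounded gradients, and $|\nabla v_j(0)|$ is a positive constant. They satisfy \eqref{eq:almost} on discs that exhaust $\C$, because rescaling only improves the last term of that inequality. A subsequence converges in $C^1_{\mathrm{loc}}$ to a nonconstant solution $w:\C\to N$ of \eqref{eq:EL}, with $\int|\nabla w|^2\le K/(1-\kappa)$.

A point has zero capacity, and the right-hand side of \eqref{eq:EL} is integrable. Hence $w$ is an $H^1$ weak solution on $\Sp^2=\C\cup\{\infty\}$. By a theorem of Rivi\`ere \cite[Theorem~I.2]{Riv}, every $H^1$ critical point of $\frac12\int|\dd w|^2+\int w^*\Theta$, from a planar disc into a compact manifold with a smooth $2$-form $\Theta$, is continuous. So $w$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem B]
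By Subsection~\ref{sub:split}, $M$ has a regular splitting with compact slice $S$, and $M$ is homotopy equivalent to $S$. Part (b) is Proposition~\ref{prop:genus}.

In case (a), Whitehead's theorem gives $\pi_k(S)\ne0$ for some $k\ge2$. Let $w$ be the solution given by Proposition~\ref{prop:sphere}. As $\Sp^2$ is simply connected, $w$ lifts to a map $(u,\varphi)$ into $S\times\R$, and the closed form $\vartheta$ has a primitive $t$. By Proposition~\ref{prop:duality}, $X=(u,t)$ is harmonic. It is weakly conformal, because $\Sp^2$ carries no nonzero holomorphic quadratic differential. By \eqref{eq:minmax} and \eqref{eq:coercive}, $E(X)=\Eh(w)>0$. So $X$ is an extremal surface, by Lemma~\ref{lem:conf}.
\end{proof}

\begin{proof}[Proof of the Corollary]
If the closed three-manifold $S$ is not aspherical, we apply part (a) of Theorem~B. Otherwise, by the geometrization theorem, either $\pi_1(S)$ contains $\Z^2$ or $S$ is finitely covered by a hyperbolic manifold (see \cite{AFW}). In the second case, $\pi_1(S)$ contains the fundamental group of a closed oriented surface of genus at least two, by the theorem of Kahn and Markovi\'c \cite{KM}. In both cases the inclusion of the subgroup is induced by a map, since $S$ is aspherical, and part (b) applies.
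\end{proof}

\section{Final remarks}

\begin{rem}
By \eqref{eq:minmax}, the disc of Theorem~A has area
\[
\min_u\ \max_{t\in H^1_0(\D)}E(u,t),
\]
where $u$ ranges over the continuous $H^1$ discs in $S$ that span $\Gamma$. Taking $t=0$, we see that this area is at least the least area of a disc spanning $\Gamma$ inside the slice. This agrees with the maximin picture of \cite{Wall}.
\end{rem}

\begin{rem}
If $\omega=0$, then the minimizers have $\xi=0$ and $t$ constant, and we recover the Riemannian theorems in $(S,h)$. In a static spacetime, Theorem~A goes beyond the Riemannian theory as soon as $\Gamma$ does not lie in a static slice. Theorem~B does so when the spacetime is not static.
\end{rem}

\begin{rem}
The proof of Proposition~\ref{prop:genus} may be run with a fixed conformal structure. Then (S2) and the injectivity of $\rho$ are not needed, and one obtains a smooth harmonic map that induces $\rho$. In particular, if $S$ is compact and $\pi_2(S)=0$, every homotopy class of maps from a closed Riemann surface into $M$ contains a harmonic map.
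\end{rem}

\begin{rem}\label{rem:GRW}
Theorem~B and its Corollary fail without the Killing field. Let $g=-\dd t^2+a(t)^2h$ on $S\times\R$, with $S$ compact and $a'>0$. The field $Z=a\,\partial_t$ satisfies $\nabla Z=a'\,\mathrm{Id}$. For a weakly conformal harmonic map $X$, the divergence of $g(\dd X,Z)$ is therefore $2a'\lambda$. On a closed surface this forces $\lambda\equiv0$.
\end{rem}

\begin{rem}\label{rem:limits}
We have not proved that the singular set of our solutions is discrete, and we do not know whether it can contain arcs. At the boundary, Theorem~A gives only H\"older continuity and weak monotonicity. We have also not treated curves at the conformal boundary of an asymptotically anti-de Sitter spacetime, which are the boundary data of \cite{HRT}. For that problem Theorem~A provides solutions with a finite cutoff, when the splitting is regular, and it remains to pass to the limit.
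\end{rem}

\appendix
\section{An estimate on the singular set of a harmonic map}\label{sec:sing}

The result of this appendix does not depend on the signature of the target.

\begin{prop}\label{prop:sing}
Let $X$ be a smooth harmonic map from a connected Riemann surface into a semi-Riemannian manifold. Let $Z$ be the closed set where $\dd X$ has rank less than two. If $Z$ is not the whole surface, then it is contained in a countable union of points and smooth arcs.
\end{prop}

\begin{proof}
The operator $\nabla_{\bar z}$ defines a holomorphic structure on $X^*TM\otimes\C$, for which $X_z\,\dd z$ is a holomorphic section that is not identically zero. On a small disc $U$ around any point we can thus write $X_z=fV$. Here $f\not\equiv0$ is a holomorphic function, and $V$ is a nowhere vanishing section with $\nabla_{\bar z}V=0$. Set
\[
W=V\wedge\overline V,\qquad A=V\wedge\nabla_zV .
\]
Then $Z\cap U=\{f=0\}\cup\{W=0\}$. We measure lengths with an auxiliary Hermitian metric induced by a Riemannian one, and we shrink $U$ so that all the quantities below are bounded.

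The curvature tensor is skew-symmetric in its first two arguments, so
\[
\nabla_{\bar z}A=|f|^2\,V\wedge R(\overline V,V)V=O(|W|).
\]
Write $\overline V=aV+V'$, with $V'$ orthogonal to $V$. Then $|V'|=O(|W|)$, and $|a|=1$ at the zeros of $W$. Since $\nabla_z\overline V=0$,
\begin{equation}\label{eq:dW}
\nabla_zW=\nabla_zV\wedge\overline V=-aA+O(|W|).
\end{equation}
As $\overline W=-W$, we also have $|\nabla_{\bar z}W|=|\nabla_zW|$. In a smooth frame, the pair $\Psi=(A,W)$ therefore satisfies $|\partial_{\bar z}\Psi|\le C|\Psi|$. So it solves a linear Cauchy--Riemann system with bounded coefficients. By the Carleman similarity principle \cite[Theorem~2.2]{FHS}, either $\Psi\equiv0$ on $U$ or its zeros are isolated.

If $Z$ has an interior point in $U$, then $W$ vanishes on an open set. By \eqref{eq:dW} so does $A$, and hence $U\subset Z$. The interior of $Z$ is thus open and closed, and by assumption it is empty. So the zeros of $\Psi$ are isolated, as are those of $f$. At a zero of $W$ where $A\ne0$, formula \eqref{eq:dW} shows that some real component of $W$ has nonzero differential. Near such a point the zeros of $W$ lie on a smooth arc.
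\end{proof}

\end{document}
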